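\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{kor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb Z}
\newcommand\F{\mathcal F}
\newcommand\E{\mathcal E}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\tp}{\tilde p}
\newcommand{\eps}{\varepsilon}

\title[]{Frenkel's bound for the root multiplicities of the Feingold--Frenkel algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
I.~Frenkel conjectured an upper bound for the root multiplicities of hyperbolic Kac--Moody algebras in terms of partition numbers. The conjecture fails for $E_{10}$, but has remained open for the rank three Feingold--Frenkel algebra $A_1^{++}$. We prove it for this algebra: every root $\beta$ has multiplicity at most $p(1-(\beta,\beta)/2)$. We first rewrite a denominator identity of level $23$ as a Peterson recursion for class functions on $SU(2)$. Two specializations of this recursion, combined with a lattice point estimate, then give the bound by induction on the height.
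\end{abstract}
\maketitle

\section{Introduction}

\noindent In \cite{FF}, A.~Feingold and I.~Frenkel study the hyperbolic Kac--Moody algebra $\F=A_1^{++}$ with Cartan matrix
\[\begin{pmatrix}2&-1&0\\-1&2&-2\\0&-2&2\end{pmatrix}.\]
They show that a root $\beta$ of level one with respect to the affine subalgebra has multiplicity $p(1-(\beta,\beta)/2)$, where $p$ is the partition function. Guided by this and by the no-ghost theorem, Frenkel \cite{Fr} proposed a general upper bound for hyperbolic root multiplicities. For $\F$ it reads
\begin{equation}\label{frenkel}
\mult\beta\leq p\big(1-(\beta,\beta)/2\big).
\end{equation}
Kac, Moody and Wakimoto \cite{KMW} found that the corresponding bound is false for $E_{10}$. The inequality \eqref{frenkel} is posed as an open problem in \cite[Exercise 13.37]{Kac}.

Formulae for the multiplicities of $\F$ are known on low levels, see \cite{FF}, \cite{Kang}, \cite{BB}. The closest result valid on all levels that we know of is due to Niemann \cite{Ni}; see also \cite{KL}. He embeds $\F$ into a generalized Kac--Moody algebra of rank four whose denominator identity was found by Borcherds \cite{Bo}. This gives \eqref{frenkel} with $p(N)$ replaced by $\sum_k p(k)p(N-23k)$, plus a further term for roots divisible by $23$. That function has a larger exponential growth rate than $p$.\\

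In the present paper we prove \eqref{frenkel} for every root of $\F$ (Theorem \ref{main}). The bound is attained by all roots of level one.

We keep Niemann's lattice embedding, but use it to compare recursions rather than root spaces. The orthogonal complement of the root lattice of $\F$ is spanned by a real root of the larger algebra. In Section \ref{recursion} we use this root to turn the denominator identity into a Peterson recursion for class functions on $SU(2)$ (Proposition \ref{su2}).

In Section \ref{special} we specialize the recursion in two ways. Integration over $SU(2)$ gives a relation for a function slightly larger than $p$. Evaluation at an element of order four gives a relation for a function slightly smaller than $p$. In both cases the decompositions of $\beta$ into two large summands produce a surplus, which we bound from below in Section \ref{slices}. In Section \ref{proof} we show that the surplus excludes a minimal counterexample.

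The proof involves finitely many evaluations of elementary functions and of $p(n)$ for $n\leq145$. The decisive ones are collected in two tables. No table of root multiplicities is used.

\section{Recollections and notation}\label{notation}
\subsection{The algebra $\F$}
We refer to \cite{FF} and \cite{Kac} for the following facts. Let $Q^*$ be the lattice of triples $x=(\ell,n,m)$ with $\ell,n\in\Z$ and $m\in\frac12\Z$. Put
\[d(x)=\ell n-m^2,\quad (x,x)=-2d(x),\quad N(x)=d(x)+1,\quad t(x)=\sqrt{\max(d(x),0)}.\]
We call $\ell$ the \emph{level} of $x$. We call $x$ \emph{even} if $m\in\Z$ and \emph{odd} otherwise. It is \emph{timelike} if $d(x)>0$ and \emph{null} if $d(x)=0$.

The even vectors form the root lattice $Q$ of $\F$, with simple roots $(1,-1,0)$, $(0,1,-1)$, $(0,0,1)$. The height is $\hgt x=(\rho,x)=3\ell+2n+m$. The roots are the nonzero $x\in Q$ with $d(x)\geq-1$. Real and null roots have multiplicity one, and a root of level one has multiplicity $p(N(x))$. Every positive timelike root is conjugate under the Weyl group to a \emph{reduced} one, that is, one with $0\leq-2m\leq\ell\leq n$. The reduced root has minimal height in its orbit.

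Let $\Pi$ consist of the positive multiples of positive real roots and of all $x\in Q^*$ with $d(x)\geq0$ and $\ell+n>0$. All partition functions are zero at negative arguments. For even $x\in\Pi$ define
\[c(x)=\sum_{j\geq1,\ x/j\in Q}\frac{\mult(x/j)}{j},\qquad \tp(x)=\sum_{j\geq1,\ x/j\in Q}\frac{p(N(x/j))}{j}.\]

Throughout, $\beta=(\ell,n,m)$ is a reduced timelike root, and
\[r=t(\beta),\qquad N=r^2+1,\qquad D=2r^2+2\hgt\beta.\]
A \emph{decomposition} of $\beta$ is an ordered pair $(x,y)\in\Pi^2$ with $x+y=\beta$. It is even or odd according to the common parity of $x$ and $y$. Its weight is $w=-(x,y)$. Since $\beta$ is reduced, the reversed Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
w\geq2t(x)t(y)\geq0,\qquad t(x)+t(y)\leq r.
\end{equation}
Peterson's recursion \cite[Exercise 11.11]{Kac} states that
\begin{equation}\label{peterson}
D\,c(\beta)=\sum_{\rm even}w\,c(x)c(y).
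\end{equation}
We have $\ell\leq2r/\sqrt3$ and $\hgt\beta\leq3\ell+2r^2/\ell$. Hence, for $r\geq6$,
\begin{equation}\label{Dbound}
D\leq4r^2+12\quad(\ell\geq2),\qquad D\leq\tfrac{10}{3}r^2+18\quad(\ell\geq3).
\end{equation}

\subsection{A denominator identity of level 23}
Write $P(q)=\sum p(n)q^n$, and define $p_*$, $f$, $g$ by the generating series
\begin{gather*}
\sum p_*(n)q^n=P(q)P(q^{23}),\qquad \sum f(n)q^n=(1-q^{23})P(q)P(q^{23}),\\
\sum g(n)q^n=P(q)\prod_{i\ \rm odd}(1-q^{23i})=\frac{P(q)P(q^{46})}{P(q^{23})}.
\end{gather*}
Thus $g(n)$ counts the partitions of $n$ in which no part is an odd multiple of $23$, and
\[f(n)=p(n)+\sum_{k\geq2}a_k\,p(n-23k),\qquad a_k=p(k)-p(k-1).\]
We will use the elementary inequalities
\begin{equation}\label{elem}
p(n)\geq\sum_{i\leq n/2}p(i),\qquad p_*(n)\leq p(2n),\qquad p_*(n)\leq e^{2.621\sqrt n}.
\end{equation}
They follow respectively by adding a largest part, by taking $2$-quotients, and from $\log P(e^{-z})\leq\pi^2/6z$.

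\begin{thm}[\cite{Bo}, \cite{Ni}, \cite{Sch}]\label{denominator}
Let $L$ be the sum of the even unimodular hyperbolic plane and an even positive definite lattice of rank two and determinant $23$. For $0\neq\gamma\in L$ put
\[\mult_L\gamma=p_*\big(1-(\gamma,\gamma)/2\big)+[\gamma\in23L^*]\,p_*\big(1-(\gamma,\gamma)/46\big).\]
Let $W$ be generated by the reflections in the vectors of positive norm and nonzero multiplicity, and fix a Weyl chamber. There is a null vector $\rho_L$ with $(\rho_L,\alpha)=(\alpha,\alpha)/2$ for all simple roots $\alpha$ of $W$, and
\[e^{\rho_L}\prod_{\gamma>0}(1-e^{-\gamma})^{\mult_L\gamma}=\sum_{\sigma\in W}\det(\sigma)\,\sigma\Big(e^{\rho_L}\prod_{j\geq1}(1-e^{j\rho_L})(1-e^{23j\rho_L})\Big).\]
\end{thm}

The binary forms of discriminant $-23$ form a single genus, so $L$ is unique up to isomorphism. Choosing the Gram matrix $\left(\begin{smallmatrix}2&1\\1&12\end{smallmatrix}\right)$ we can write
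\[L=\{x+kv/2\,:\,x\in Q^*,\ k\in\Z\text{ of the same parity as }x\},\]
with $v\perp Q$ and $(v,v)=46$. In these coordinates
\begin{equation}\label{multL}
\mult_L(x+kv/2)=p_*\Big(N(x)-\frac{23k^2}{4}\Big)+[x\in23Q^*]\,p_*\Big(1+\frac{d(x)}{23}-\frac{k^2}{4}\Big).
\end{equation}
We call the second summand the \emph{long part}.

\subsection{Rademacher expansions}
Put $\kappa=\pi\sqrt{2/3}$, $\kappa_0=\kappa\sqrt{45/46}$, and $I(z)=z\cosh z-\sinh z$. Define
\[\hat p(u)=\frac{I(\kappa\sqrt u)}{2\sqrt2\,\pi u^{3/2}},\qquad \hat g(u)=\frac{I(\kappa_0\sqrt u)}{2\pi u^{3/2}}.\]
These are entire functions of order $\frac12$ whose zeros are real and less than $-3$. So on $u>-3$ they are log-concave, and their logarithmic derivatives are convex. For $u\geq100$ these derivatives are at least $\kappa/(2\sqrt u)-1/u$ and $\kappa_0/(2\sqrt u)-1/u$ respectively.

Rademacher's formula \cite{Ra} reads
\[p(n)=\frac{1}{2\sqrt2\,\pi s^3}\sum_{k\geq1}A_k\sqrt k\,I(\kappa s/k),\qquad s=\sqrt{n-1/24},\]
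with $A_1=1$ and $|A_k|\leq k$. As $I(z)/z^3$ is increasing, the terms with $k\geq2$ add up to at most $13\,I(\kappa s/2)$ in absolute value. Hence
\begin{equation}\label{rad}
|p(n)/\hat p(s^2)-1|\leq6.5\,e^{-\kappa s/2}\qquad(n\geq4).
\end{equation}
Together with the values of $p(n)$ for $n<20$, this gives
\begin{align}
p(n)&\geq\frac{e^{\kappa s}}{4\sqrt3\,s(s+0.85)}\quad(n\geq1),\qquad p(n)\geq\frac{e^{\kappa s}}{4\sqrt3\,s(s+0.6)}\quad(n\geq2),\label{plow}\\
p(n)&\leq\frac{e^{\kappa s}}{4\sqrt3\,s^2}\Big(1-\frac{0.38}{s}\Big)\quad(n\geq46).\label{pup}
\end{align}

The series $\sum g(n)q^{n-1}$ is the eta quotient $\eta(23\tau)/\eta(\tau)\eta(46\tau)$, of weight $-\frac12$. Zuckerman's exact formula \cite{Zu} gives
\[g(n)=\frac{1}{2\sqrt2\,\pi t^3}\sum_{k\geq1}\sum_{e}B_{k,e}\sqrt k\,I(\kappa\sqrt e\,t/k),\qquad t=\sqrt{n-1}.\]
Here $e$ runs over $24$ times the pole orders at the cusps of denominator $k$. By the transformation law of $\eta$, these form the sets $\{\frac{45}{46},\frac{21}{46}\}$, $\{\frac{24}{23}\}$, $\emptyset$, $\{24\}$ for $\gcd(k,46)=1,2,23,46$. Moreover $B_{1,e}=\sqrt2$ and $|B_{k,e}|\leq\sqrt2\,k$. As before, the terms with $k\geq2$ add up to at most $47\,I(1.3102\,t)$ in absolute value. Therefore
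\begin{equation}\label{zuck}
-18e^{-1.226t}\leq g(n)/\hat g(t^2)-1\leq0.69\,e^{-0.803t}+18e^{-1.226t}\qquad(t\geq10).
\end{equation}

We measure the quotient $g/p$ by the function
\[\Phi(t)=\begin{cases}0,&0\leq t\leq3.2,\\ \Phi(10)\,(t-3.2)^2/6.8^2,&3.2\leq t\leq10,\\ (\kappa-\kappa_0)t-0.3349+1.2334/t-0.957/t^2,&t\geq10.\end{cases}\]
Here $\kappa-\kappa_0\approx0.0280347$ and $\Phi(10)\approx0.059217$. The one-sided derivatives at $10$ are about $0.0174$ and $0.0176$, and $\Phi$ is convex and nondecreasing. Expanding in $1/t$ we find
\begin{multline*}
\log\frac{\hat p(t^2+23/24)}{\hat g(t^2)}=(\kappa-\kappa_0)t-0.335584\\+\frac{1.233418}{t}-\frac{0.95665}{t^2}-\frac{0.107}{t^3}+\frac{0.53}{t^4}+\cdots,
\end{multline*}
with rounded coefficients. The omitted terms are below $10^{-5}$ for $t\geq10$. Thus
\begin{equation}\label{Phi}
0.00065\leq\Phi(t)+\log\frac{\hat g(t^2)}{\hat p(t^2+23/24)}\leq0.00075\qquad(t\geq10).
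\end{equation}

For a decomposition of $\beta$, and for $0\leq u\leq r$, we put
\[G(x,y)=\Phi(r)-\Phi(t(x))-\Phi(t(y)),\qquad G_r(u)=\Phi(r)-\Phi(u)-\Phi(r-u).\]
The function $G_r(u)$ is concave in $u$ and vanishes at $u=0$. It is nondecreasing in $r$, and in $u\in[0,r/2]$. If $t(x)\leq t(y)$, then by \eqref{cs}
\begin{equation}\label{gap}
G(x,y)\geq G_r(u)\geq0\qquad\text{for }t(x)\leq u\leq\min(r-t(y),r/2).
\end{equation}

\section{A Peterson recursion for class functions on $SU(2)$}\label{recursion}
\subsection{The recursion}
For $\gamma\in L$ put $C(\gamma)=\sum_{j\geq1}\mult_L(\gamma/j)/j$, the sum ranging over the $j$ with $\gamma/j\in L$. For $x\in\Pi$ put
\[C_k(x)=C(x+kv/2),\qquad c_x(\theta)=\sum_kC_k(x)e^{ik\theta},\]
where $k$ has the parity of $x$. This is an even trigonometric polynomial, which we regard as a class function on $SU(2)$. We expand it in the irreducible characters $\chi_k(\theta)=\sin((k+1)\theta)/\sin\theta$:
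\[c_x=\sum_{k\geq0}m_k(x)\chi_k,\qquad m_k(x)=C_k(x)-C_{k+2}(x).\]

\begin{pro}\label{su2} We have
\[D\,c_\beta+\tfrac{23}{2}\big(c_\beta''+2\cot\theta\,c_\beta'\big)=\sum_{(x,y)}\big(w\,c_xc_y+\tfrac{23}{2}\,c_x'c_y'\big),\]
the sum ranging over all decompositions of $\beta$.
\end{pro}

\begin{proof} By \eqref{multL}, a real root $x+kv/2$ of $L$ either is a real root of $\F$ or satisfies $d(x)\geq0$. So $v^\perp$ is the only mirror which meets the open Weyl chamber of $\F$. We can therefore choose the chamber of $L$ so that $v$ and the three simple roots of $\F$ are simple. Then $\rho_L=\rho+v/2$. The positive roots are $v$ and the roots $x+kv/2$ with $x\in\Pi$.

All exponents on the right hand side of Theorem \ref{denominator} are null, so both sides are killed by the operator $e^\gamma\mapsto(\gamma,\gamma)e^\gamma$. The left hand side equals $e^{\rho_L}\exp(-\sum C(\gamma)e^{-\gamma})$. As in Peterson's argument it follows that
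\[(\gamma,2\rho_L-\gamma)C(\gamma)=-\sum_{\gamma'+\gamma''=\gamma}(\gamma',\gamma'')C(\gamma')C(\gamma'').\]
Take $\gamma=\beta+kv/2$ and write $C_k=C_k(\beta)$. Since $C(jv)=1/j$, moving the terms with $\gamma'$ or $\gamma''$ in $\Z v$ to the left gives
\begin{multline*}
\big(D-\tfrac{23}{2}k^2+23k\big)C_k+46\sum_{j\geq1}(k-2j)C_{k-2j}\\=\sum_{(x,y)}\ \sum_{k'+k''=k}\big(w-\tfrac{23}{2}k'k''\big)C_{k'}(x)C_{k''}(y).
\end{multline*}
Using $C_k=C_{-k}$, the left hand side becomes
\[DC_k-\tfrac{23}{2}\Big(k(k+2)C_k+4\sum_{j\geq1}(k+2j)C_{k+2j}\Big).\]
By Freudenthal's formula for $SU(2)$, the bracket describes the operator which multiplies $\chi_j$ by $j(j+2)$. This operator is $-\partial_\theta^2-2\cot\theta\,\partial_\theta$.
\end{proof}

Integrating over $SU(2)$ yields
\begin{equation}\label{haar}
D\,m_0(\beta)=\sum_{(x,y)}\sum_{k\geq0}\big(w+\tfrac{23}{2}k(k+2)\big)m_k(x)m_k(y).
\end{equation}
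At $\theta=\pi/2$ we have $c_x'=0$ for even $x$ and $c_x=0$ for odd $x$. Hence
\begin{equation}\label{four}
D\,c_\beta(\tfrac\pi2)+\tfrac{23}{2}c_\beta''(\tfrac\pi2)=\sum_{\rm even}w\,c_x(\tfrac\pi2)c_y(\tfrac\pi2)+\tfrac{23}{2}\sum_{\rm odd}c_x'(\tfrac\pi2)c_y'(\tfrac\pi2).
\end{equation}

\subsection{Imprimitive vectors and signs}
If $d(x)<0$, then $c_x$ is the constant $c(x)=\tp(x)$. A null vector $x$ is even and has $c(x)=\tp(x)$. Its function $c_x$ is again this constant, unless $x=23z$ with $z\in Q$. In that case \eqref{multL} gives
\begin{equation}\label{null}
c_x(\theta)=\tp(x)+\sum_{j\geq1,\ z/j\in Q}\frac{\chi_2(j\theta)}{j},\qquad\chi_2(j\theta)=\chi_0+\chi_{2j}-\chi_{2j-2}.
\end{equation}
For even timelike $x$ we write
\begin{equation}\label{split}
c_x(\theta)=\sum_{j\in\Z}p_*(N(x)-23j^2)e^{2ij\theta}+\tp(x)-p(N(x))+\mathcal R_x(\theta).
\end{equation}
The first sum has integral $f(N(x))$ over $SU(2)$. By the triple product identity its value at $\pi/2$ is $g(N(x))$. The remainder $\mathcal R_x$ has nonnegative coefficients, and degree at most $t(x)/2$ by \eqref{multL}. We put $\eps(x)=\mathcal R_x(0)$, so that $|\mathcal R_x|\leq\eps(x)$.

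\begin{lem}\label{small} Let $x\in\Pi$ be even and timelike, and write $n=N(x)$, $t=t(x)$.
\begin{enumerate}
\item If $n\leq101$, then $\eps(x)\leq p(\lfloor(n-20)/4\rfloor)$. In particular $c_x=\tp(x)$ for $n\leq19$.
\item The quotient of $\eps(x)+\tp(x)-p(n)$ by $e^{-\Phi(t)}p(n)$ is at most $2.5\cdot10^{-4}$ for $t\geq10$, and at most $3\cdot10^{-5}$ for $t\geq12$.
\item We have $c_x(\pi/2)\geq e^{-\Phi(t)}\tp(x)$ and $g(n)\geq e^{-\Phi(t)}p(n)$.
\end{enumerate}
\end{lem}

\begin{proof} Leave aside the long part, which for timelike $y\in Q^*$ requires $t(y)>19.9$. Then $\sum_k\mult_L(y+kv/2)$ equals
\[p(N(y))+3p(N(y)-23)+4p(N(y)-46)+7p(N(y)-69)+13p(N(y)-92)+\cdots\]
for even $y$. For odd $y$, with $M=d(y)-19/4$, it equals
\[2p(M)+2p(M-23)+6p(M-46)+8p(M-69)+14p(M-92)+\cdots.\]
Let $n\leq101$. If $x/2$ is an odd vector of $Q^*$, then $\eps(x)=p((n-20)/4)$. Otherwise $\eps(x)\leq5$, and $\eps(x)=0$ for $n\leq76$. This proves (1).

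For $t\leq20$ the same formulae give
\[\eps(x)+\tp(x)-p(n)\leq64\,p(\lfloor(t^2-19)/4\rfloor)+3\,p(\lfloor t^2/4\rfloor+1).\]
For $t\geq20$ the left hand side is at most $t^2e^{1.32t}$ by \eqref{elem}. Now (2) follows from \eqref{rad}. The worst cases are $t=10$, $12$ and $20$, where the quotients are below $2.4\cdot10^{-4}$, $2.3\cdot10^{-5}$ and $2.2\cdot10^{-5}$.

By \eqref{split} we have $c_x(\pi/2)/\tp(x)\geq(g(n)-\eps(x))/p(n)$. So for (3) it suffices to show that the last quotient is at least $e^{-\Phi(t)}$. For $t\geq10$ this follows from \eqref{rad}, \eqref{zuck}, \eqref{Phi} and (2). For $n\leq19$ it is trivial. For $20\leq n\leq101$ it follows from
\[\frac{p(n-23)+p(n-69)+p(\lfloor(n-20)/4\rfloor)}{p(n)}\leq1-e^{-\Phi(\sqrt{n-1})},\]
which is read off from the values of $p$. The closest cases are $n=20$, with $0.00160<0.00171$, and $n=101$, with $0.0567<0.0574$.
\end{proof}

For odd $x$ we write $M(x)=d(x)-19/4$ from now on.

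\begin{lem}\label{signs} Let $x\in\Pi$ be timelike.
\begin{enumerate}
\item If $t(x)\leq30$, then $m_k(x)\geq0$ for all $k$. If moreover $x$ is odd, then $m_1(x)\geq p(M(x))$.
\item If $x$ is odd, then $c_x'(\pi/2)\leq0$.
\end{enumerate}
\end{lem}

\begin{proof} (1) Let $k\geq2$, $\gamma=x+kv/2$ and $n=1-(\gamma,\gamma)/2$. The long part in \eqref{multL} is nonincreasing in $k\geq0$. Hence
\[m_{k-2}(x)\geq\sum_{i=1}^{k-1}f(n+23i)-\sum_{j\geq2,\ j\mid k}\frac{\mult_L(\gamma/j)}{j}.\]
Since $t(x/j)\leq15$, the vectors $\gamma/j$ have no long part. We claim that $\mult_L(\gamma/j)\leq p(n+23)$ for every $j\geq2$.

If $n\geq1$, this follows from $p_*(i)\leq p(2i)$. If $n\leq0$ and $\gamma/j$ is a root, then it has norm $2$ and multiplicity one. In that case $n=1-j^2$, and $t(x/j)\geq\sqrt{19}/2$ forces $j\leq13$. The claim is clear for $j\leq4$. For $5\leq j\leq13$ we use instead that $\gamma/j$ gives the only negative term, and that $n+23(k-1)\geq0$, so that $f(n+23(k-1))\geq1$.

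As there are at most $k-1$ negative terms and $f\geq p$, we get $m_{k-2}(x)\geq0$. For $k=3$ the term $f(n+46)\geq p(M(x))$ is left over.

(2) By Jacobi's identity, the first summand of \eqref{multL} contributes $-2b(M)$ to $c_x'(\pi/2)$, where $M=M(x)$ and
\[\sum b(i)q^i=\frac{P(q)P(q^{23})}{P(q^{46})^3}=\frac{P(q)}{P(q^{46})}\sum_{i\geq0}q^{23i(i+1)/2}.\]
So $0\leq b(i)\leq p_*(i)$. Moreover $b(M)$ is at least the number of partitions of $M$ into odd parts. Therefore
\[b(M)\geq p(\lfloor M/2\rfloor)\geq\sum_{i\leq M/4}p(i).\]
Each $x/j\in Q^*$ with $j\geq3$ contributes $\pm2b(M(x/j))$. We have $b(M(x/j))\leq p(2M(x/j))$, and the numbers $2M(x/j)$ are distinct and smaller than $\lfloor M/4\rfloor$. Long parts occur only if $t=t(x)>19.9$. They contribute at most $2t^2p(\lfloor2+2t^2/23\rfloor)$ in absolute value, which is less than $2p(\lfloor M/4\rfloor)$ by \eqref{rad}. Hence the term $-2b(M)$ dominates.
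\end{proof}

\section{Two specializations of the recursion}\label{special}
In this section $\ell\geq2$.

\subsection{Evaluation at an element of order four}
For $r\geq12$ define
\begin{gather*}
\lambda=23\Big(\frac{\kappa_0}{2\sqrt{r^2-11.5}}-\frac{1}{r^2-11.5}\Big),\qquad S(z)=\sum_{i\ \rm odd}\ \sum_{j\geq1}je^{-ijz}=\sum_{i\ \rm odd}\frac{1}{4\sinh^2(iz/2)},\\
Y=92\,S(\lambda)+46\,\ell\,S(\ell\lambda).
\end{gather*}
We have $\lambda\leq2.362$, $\lambda\geq28.3/r$ and $\lambda\geq29.17/(r+0.79)$. The functions $zS(z)$ and $z^2S(z)$ are decreasing.

\begin{pro}\label{propfour} For $r\geq12$ we have
\[\frac{1}{p(N)}\sum_{\rm even}w\,\tp(x)\tp(y)\,e^{G(x,y)}\leq1.001\,D+1.002\,Y.\]
\end{pro}

\begin{proof} Write $Z=e^{-\Phi(r)}p(N)$. We first show that for $h\geq1$, and for even timelike $y$ with $N(y)=N-23h$,
\begin{equation}\label{decay}
g(N-23h)\leq1.002\,Ze^{-\lambda h},\qquad e^{-\Phi(t(y))}\tp(y)\leq1.002\,Ze^{-\lambda h}.
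\end{equation}
The function $\hat g$ is log-concave with convex logarithmic derivative. So $\hat g(r^2-u)\leq\hat g(r^2)e^{-\lambda u/23}$ for $23\leq u\leq r^2$. For $N-23h\geq101$, the claim now follows from \eqref{zuck}, \eqref{Phi} and Lemma \ref{small}. It extends to smaller arguments because $g(i+1)\geq1.12\,g(i)$ for $1\leq i\leq100$, while $e^{\lambda/23}<1.109$. This margin also absorbs the factor $\tp(y)/p(N(y))$.

Next we bound the left hand side of \eqref{four}. By \eqref{split}, \eqref{zuck}, \eqref{Phi} and Lemma \ref{small},
\[c_\beta(\tfrac\pi2)\leq1.00085\,Z.\]
Differentiating the triple product twice and using \eqref{decay}, we find
\[\tfrac{23}{2}c_\beta''(\tfrac\pi2)\leq92\sum_{i\ \rm odd}\sum_{j\geq1}j\,g(N-23ij)+\tfrac{23}{8}r^2\eps(\beta)\leq\big(1.002\cdot92\,S(\lambda)+10^{-4}r^2\big)Z.\]

On the right hand side of \eqref{four} the odd terms are nonnegative by Lemma \ref{signs}. For even $x$ we have $c_x(\pi/2)\geq e^{-\Phi(t(x))}\tp(x)$, unless $x=23z$ is null. In that case \eqref{null} gives
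\[c_x(\tfrac\pi2)\geq\tp(x)-l(z)\geq0,\qquad l(z)=\sum_{i\ {\rm odd},\ z/i\in Q}1/i.\]
So the right hand side is at least
\[e^{-\Phi(r)}\sum_{\rm even}w\,\tp(x)\tp(y)e^{G(x,y)}-2\sum_{x=23z\ \rm null}w\,l(z)\,e^{-\Phi(t(y))}\tp(y).\]
In the last sum $w=23|(z,\beta)|$ and $N(y)=N-w$. We split it into three parts.

The terms with $z$ of level zero and $y$ timelike contribute at most $1.002\cdot46\,\ell\,S(\ell\lambda)Z$ by \eqref{decay}.

If $z=(\ell',n',m')$ has $\ell'\geq1$, then
\[|(z,\beta)|=\frac{\ell}{\ell'}\Big(m'-\frac{m\ell'}{\ell}\Big)^2+\frac{\ell'r^2}{\ell}\geq0.86\,r.\]
The inequality $|(z,\beta)|\leq Kr$ forces $l(z)\leq\ell'\leq1.16K$, and it has at most $1.16K(2K+1)$ solutions. Since $\lambda r\geq28.3$, those of these terms in which $y$ is timelike contribute less than $10^{-6}rZ$.

Finally suppose that $y$ is not timelike. There are at most $r^2/8$ such terms, and each has $w\leq6r^2$ and $l(z),\tp(y)\leq r$. They contribute at most $2r^6<10^{-3}Z$.

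As $D\geq2r^2$, all the small errors together are less than $0.00015\,DZ$.
\end{proof}

\subsection{Integration over the group}
Put
\[E=\sum_{\rm odd}\big(w+\tfrac{69}{2}\big)\,p(M(x))\,p(M(y)).\]

\begin{pro}\label{prophaar} For $r\leq30$ we have
\[D\,m_0(\beta)\geq\sum_{\rm even}w\,m_0(x)m_0(y)+E-0.1\,p(N).\]
For $r\leq12$ the last term can be omitted.
\end{pro}

\begin{proof} By Lemma \ref{signs}, the terms of \eqref{haar} with $k=1$ add up to at least $E$. By the same lemma and \eqref{null}, a negative term can only arise as follows. One summand, say $x=23z$, is null and $z/i\in Q$ for some $i\geq3$. Moreover $k=2i-2$, $m_k(x)\geq-1/i$ and $0<m_k(y)\leq C_k(y)$.

Then $d(y)=r^2-w\geq0$. If $z$ had positive level, we would get $w\geq69\cdot0.86\,r>r^2$. So $z=(0,ij,0)$ and $w=23ij\ell$. The vector $y$ cannot be null, since then $23\mid\ell$ and $w>900$. If $r\leq12$, then $d(y)\leq6$ and $C_k(y)=0$, so there are no negative terms.

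Let $12\leq r\leq30$. The negative terms add up, in absolute value, to at most
\[2\sum_{i\geq3,\ j\geq1}\big(23j\ell+46(i-1)\big)\Big(p_*\big(N-23ij\ell-23(i-1)^2\big)+\eps(y)\Big).\]
By Lemma \ref{small} we have $\eps(y)\leq0.002\,p(N(y))$. The properties of $\hat p$ from Section \ref{notation} give
\begin{equation}\label{pdecay}
\hat p(u-23h)\leq e^{-29h/r}\hat p(u)\qquad(u=N-\tfrac1{24},\ \ 2\leq h\leq N/23).
\end{equation}
Hence $p(N-23h)\leq2e^{-29h/30}p(N)$ and $p_*(N-23h)\leq4.2\,e^{-29h/30}p(N)$ for $h\geq2$. The resulting bound is largest for $\ell=2$. There the term $(i,j)=(3,1)$ gives less than $0.08\,p(N)$, and the others less than $0.01\,p(N)$.
\end{proof}

\begin{kor}\label{low} Let $x\in\Pi$ be even. If $t(x)\leq12$, then $m_0(x)\geq c(x)$. If $x$ is a root with $N(x)\leq19$, then $\mult x=p(N(x))$.
\end{kor}

\begin{proof} Both statements hold if $x$ is not timelike or has level one. For timelike $x$ they are invariant under the Weyl group. So we can assume that $x=\beta$ is reduced with $\ell\geq2$, and use induction on the height. The first statement follows by comparing Proposition \ref{prophaar} with \eqref{peterson}.

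If $N\leq19$, then \eqref{cs} shows that no odd decomposition contributes to \eqref{haar}. As $\hgt\beta<46$, no summand is divisible by $23$. So \eqref{haar} says that $\tp$ satisfies \eqref{peterson}. Hence $c=\tp$ in this range, and the second statement follows.
\end{proof}

We also need to control the quotient $\psi(t)=f(t^2+1)/p(t^2+1)$, defined for $t^2\in\Z$. With $s=\sqrt{r^2+23/24}$ put
\[U(r)=\sum_{k\geq2}a_ke^{-29k/r},\qquad V(r)=\frac{e^{3/s}}{s}\sum_{k\geq2}a_k\,\frac{23\kappa k}{2s}\,e^{-23\kappa k/2s}.\]
Both functions are increasing on $[10,30]$.

\begin{lem}\label{psi} For $12\leq r\leq30$ and $10\leq t\leq r$ we have
\[\psi(r)-1\leq U(r)+2\cdot10^{-5},\qquad\psi(r)-\psi(t)\leq V(r)(r-t)+2\cdot10^{-5}.\]
\end{lem}

\begin{proof} Put $s^2=t^2+23/24$. By \eqref{rad}, for $10\leq t\leq30$ the number $\psi(t)-1$ differs by less than $5\cdot10^{-6}$ from $\sum a_kh_k(t)$, where
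\[h_k(t)=\hat p(s^2-23k)/\hat p(s^2)\]
and the sum ranges over $k\geq2$ with $s^2-23k\geq1$. So the first inequality follows from \eqref{pdecay}.

Regard $\sum a_kh_k$ as a function of a real variable $t$. Its jumps add up to less than $10^{-6}$. Write $s^2-23k=z^2s^2$, so that $1/s\leq z\leq1$, and put $\Lambda=23\kappa k/2s$. Then
\[\kappa s(1-z)=\Lambda+\tfrac12\kappa s(1-z)^2\leq\Lambda z^{-1/2}.\]
The function $(\log\hat p)'(u)-\kappa/(2\sqrt u)$ is increasing for $u\geq1$. Therefore $h_k'/h_k\leq\kappa(1-z)/z$. We also have $h_k\leq z^{-2}e^{-\kappa s(1-z)}$. Thus
\[h_k'(t)\leq\frac{\Lambda e^{-\Lambda}}{s}\,z^{-7/2}e^{-\kappa s(1-z)^2/2}\leq\frac{\Lambda e^{-\Lambda}}{s}\,e^{3/s},\]
where the last step holds for $10\leq s\leq31$ by maximizing over $z\in[1/s,1]$. So the derivative of $\sum a_kh_k$ is at most $V(t)\leq V(r)$.
\end{proof}

\section{Counting decompositions level by level}\label{slices}
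We continue to assume $\ell\geq2$. Fix a parity. Put $e_0=23/24$ in the even case and $e_0=-115/24$ in the odd case, and let $s(x)=\sqrt{d(x)+e_0}$. Thus $s(x)^2+1/24$ equals $N(x)$ for even $x$ and $M(x)$ for odd $x$.

\begin{lem}\label{slice} Let $0<\ell'<\ell$ and $h\in\{0,1\}$. Put
\[\tau=\ell'/\ell,\qquad\nu=\tau(1-\tau),\qquad R=\sqrt{r^2+e_0/\nu},\]
and assume $R\geq4.7$ and $\nu(R-1)\geq0.8$. Then
\begin{multline*}
\sum\Big(1-\frac{h}{s(x)}\Big)\Big(1-\frac{h}{s(y)}\Big)e^{\kappa(s(x)+s(y))}\\ \geq e^{\kappa R}\sqrt{1-\frac1R}\,\Big(\frac{4.8(\nu R-h)(R-1.2)}{\ell}-1.54\sqrt{\nu R}\Big),
\end{multline*}
where the sum ranges over the decompositions of the given parity such that $x$ has level $\ell'$ and $s(x),s(y)>h$.
\end{lem}

\begin{proof} We can assume that the right hand side is positive. Write $x=(\ell',n',m')$, $\Delta=m'-\tau m$, $s_1=s(x)$ and $s_2=s(y)$. A direct computation gives
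\begin{equation}\label{ellipse}
\frac{s_1^2}{\tau}+\frac{s_2^2}{1-\tau}=T^2,\qquad T^2:=R^2-\frac{\Delta^2}{\nu}.
\end{equation}
We only keep the values of $\Delta$ with $T\geq R-2$.

First fix $\Delta$ and sum over $n'$. Then $A=s_1^2/\ell'$ runs through a coset of $\Z$. The summand $F(A)$ is a log-concave function of $A$, so its sum is at least $\int F\,dA-\max F$. Parametrize \eqref{ellipse} by
\[s_1=T(\tau\cos\delta+\sqrt\nu\sin\delta),\qquad s_2=T((1-\tau)\cos\delta-\sqrt\nu\sin\delta).\]
Then $s_1+s_2=T\cos\delta$, so $\max F\leq e^{\kappa T}$. Moreover $dA=2s_1s_2\,d\delta/(\ell\sqrt\nu)$. Hence
\[\int F\,dA=\frac{2}{\ell\sqrt\nu}\int_{s_1,s_2>h}(s_1-h)(s_2-h)e^{\kappa T\cos\delta}\,d\delta.\]
Put $z=2\sin(\delta/2)$ and $B=\nu T^2-hT+h$. The part of $(s_1-h)(s_2-h)$ which is even in $\delta$ is
\[\nu T^2\cos2\delta-hT\cos\delta+h\geq B-2\nu T^2z^2.\]
On the symmetric interval where the last expression is nonnegative, we have $\cos\delta\geq\frac34$ and so $s_1+s_2\geq2$. At the points of this interval outside the domain of integration, the integrand is therefore nonpositive. It follows that
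\begin{align*}
\int F\,dA&\geq\frac{2e^{\kappa T}}{\ell\sqrt\nu}\int_{\mathbb R}(B-2\nu T^2z^2)e^{-\kappa Tz^2/2}dz\geq\frac{2e^{\kappa T}}{\ell}\sqrt{\frac{2\pi}{\kappa\nu}}\;H(T),\\
H(T)&:=\frac{\nu T^2-(0.78\nu+h)T+h}{\sqrt T}.
\end{align*}

Now sum over $\Delta$, which also runs through a coset of $\Z$. Put $\varsigma^2=\nu(R-1)/\kappa\geq0.31$. The condition $T\geq R-2$ means $\Delta^2\leq4\kappa\varsigma^2$, and it implies $\kappa(R-T)\leq\Delta^2/2\varsigma^2$. Consider the weights $e^{-\Delta^2/2\varsigma^2}$ on this range. By Poisson summation and the Gaussian tail estimate, their total mass is at least $0.98\sqrt{2\pi}\,\varsigma$, and the mean of $\Delta^2$ is at most $1.06\,\varsigma^2$. So the mean of $T$ is at least $R-0.21$.

The function $H$ is convex, and increasing on $[R-0.21,R]$. By Jensen's inequality the total sum is at least
\[0.98\sqrt{2\pi}\,\varsigma\,e^{\kappa R}\Big(\frac2\ell\sqrt{\frac{2\pi}{\kappa\nu}}\,H(R-0.21)-1\Big).\]
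Since $H(R-0.21)\geq(\nu R-h)(R-1.2)/\sqrt R$, the lemma follows.
\end{proof}

We apply this to the odd decompositions.

\begin{pro}\label{odd} Let $r_1\leq r\leq r_2$ for a row of Table \ref{tabE}. Then $E\geq\E r^2p(N)$ if $\ell\geq3$, and $E\geq1.2\,\E r^2p(N)$ if $\ell=2$.
\end{pro}

\begin{table}[ht]
\[\begin{array}{cc|ccc|c}
r_1^2&r_2^2&\mu&\sigma&J&\E\\\hline
45&64&7&0.14&1.09&0.00097\\
64&90&5&0.25&1.09&0.0061\\
90&115&5&0.25&1.09&0.0136\\
115&130&4&0.25&1.09&0.0209\\
130&144&3.5&0.31&1.09&0.0313\\\hline
12^2&13^2&3.5&0.31&1.05&0.0349\\
13^2&15^2&3.1&0.35&1&0.0462\\
15^2&17^2&3.1&0.35&0.92&0.0589\\
17^2&19^2&3.1&0.35&0.92&0.075\\
19^2&22^2&2.5&0.40&0.92&0.103\\
22^2&25^2&2.2&0.42&0.92&0.134\\
25^2&27^2&2.2&0.42&0.92&0.158\\
27^2&29^2&2&0.45&0.92&0.184\\
29^2&30^2&2&0.45&0.92&0.199
\end{array}\]
\caption{Lower bounds for the odd decompositions.}\label{tabE}
\end{table}

\begin{proof} Consider an odd decomposition with $s_1,s_2>0$, in the notation of Lemma \ref{slice}. By \eqref{cs} we have $w+69/2\geq2s_1s_2+44$. By \eqref{ellipse} we have $s_1s_2\leq\sqrt\nu R^2/2$ and $s_1+s_2\leq R$. So by \eqref{plow} the corresponding term of $E$ is at least
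\[\frac{\sqrt\nu R^2+44}{12\sqrt\nu R^2(\sqrt\nu R^2+1.7R+1.45)}\,e^{\kappa(s_1+s_2)}.\]
Put $s=\sqrt{r^2+23/24}$ and $z=1-4\nu=(2\tau-1)^2$. By Lemma \ref{slice} with $h=0$, and by \eqref{pup}, the level $\ell'$ contributes to $E/(r^2p(N))$ at least
\begin{equation}\label{level}
\frac{1.385}{\ell}\,J(R,\nu)\,e^{\kappa(R-s)}\Big(\sqrt{1-z}-\frac{0.642\,\ell}{(R-1.2)\sqrt R}\Big),
\end{equation}
where
\[J(R,\nu)=\Big(1-\frac{1.2}{R}\Big)\sqrt{1-\frac1R}\;\frac{\sqrt\nu R^2+44}{\sqrt\nu R^2+1.7R+1.45}.\]
We only use the levels with $z\leq1/\mu$. For these the hypotheses of Lemma \ref{slice} hold, and $J(R,\nu)$ is at least the tabulated number $J$. Define
\begin{gather*}
R_*=\sqrt{r_1^2-\frac{115\mu}{6(\mu-1)}},\qquad b=\frac{0.742\,r_1}{(R_*-1.2)\sqrt{R_*}},\\
\Lambda=\exp\Big(\kappa\sqrt{r_1^2-115/6}-\kappa\sqrt{r_1^2+23/24}\Big).
\end{gather*}
Also put $b_1=24.6/R_*$ and $b_2=\max(1,0.59/(1-b))$. Then
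\[e^{\kappa(R-s)}\geq\Lambda\Big(1-\frac{b_1z}{1-z}\Big).\]
Since $\ell\leq2r/\sqrt3$ and $z\leq\frac12$, the bracket in \eqref{level} is at least $(1-b)(1-b_2z)$. In each row $\mu\geq b_1+b_2$. So \eqref{level} is at least $1.385\,J\Lambda(1-b)(1-\mu z)/\ell$.

It remains to sum over $\ell'$. The trapezoidal rule for a parabola gives
\[\frac1\ell\sum_{\ell'}\max\big(0,1-\mu(2\ell'/\ell-1)^2\big)\geq\frac{2}{3\sqrt\mu}\Big(1-\frac{\mu}{\ell^2}\Big).\]
For $\ell\geq7$ this is at least the tabulated $\sigma$. For $3\leq\ell\leq6$ one checks directly that the left hand side is at least $\sigma$. The number $\E$ is $1.385\,J\Lambda(1-b)\sigma$, rounded down.

If $\ell=2$, there is one level. It has $z=0$, and its bracket is at least $1-0.26\,b$. In each row $b\geq0.14$ and $\sigma\leq0.45$, so $\frac12(1-0.26\,b)\geq1.2\,\sigma(1-b)$.
\end{proof}

\section{The bound on root multiplicities}\label{proof}

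\begin{thm}\label{main} Every root $\beta$ of $\F$ satisfies
\[\mult\beta\leq p\big(1-(\beta,\beta)/2\big).\]
\end{thm}

Suppose that $\beta$ is a positive counterexample of minimal height. Then $\beta$ is timelike and reduced, and $\ell\geq2$. For the summands of even decompositions we have $c\leq\tp$, by minimality. So \eqref{peterson} gives
\begin{equation}\label{counter}
\sum_{\rm even}w\,\tp(x)\tp(y)\geq\sum_{\rm even}w\,c(x)c(y)>D\,p(N).
\end{equation}
We derive a contradiction in each of three ranges of $r$.

\subsection{The range $r\leq12$}
Proposition \ref{prophaar}, Corollary \ref{low} and \eqref{peterson} give
\[c(\beta)\leq m_0(\beta)-E/D.\]
Suppose first that $r^2\leq75$. Then every $\beta/j\in Q$ with $j\geq2$ has $N(\beta/j)\leq19$. By Corollary \ref{low},
\[c(\beta)=\mult\beta+\tp(\beta)-p(N).\]
The remainder $\mathcal R_\beta$ in \eqref{split} is a nonnegative multiple of $\cos2\theta$, whose integral over $SU(2)$ is negative. Hence $\mult\beta\leq f(N)-E/D$. For $76\leq r^2\leq144$ we use instead that $m_0(\beta)\leq f(N)+p(\lfloor r^2/4\rfloor+1)$. This follows from the formulae in the proof of Lemma \ref{small}.

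In both cases $\mult\beta\leq(1+\varrho(N))p(N)-E/D$, where
\[\varrho(N)=\frac{f(N)-p(N)+[N\geq77]\,p(\lfloor(N+3)/4\rfloor)}{p(N)}.\]
For $N\leq45$ we have $\varrho(N)=0$, a contradiction. On each of the first five ranges of Table \ref{tabE}, the function $\varrho$ is largest at the right endpoint. Upper bounds for these maxima are
\[0.000244,\quad0.00143,\quad0.00356,\quad0.0053,\quad0.0072.\]
Multiplying by $\frac{10}{3}+18/r_1^2$ gives at most
\[0.00092,\quad0.0052,\quad0.0126,\quad0.0186,\quad0.0251.\]
Each of these numbers is smaller than the corresponding $\E$. The first bound in \eqref{Dbound} is at most $1.2$ times the second. So Proposition \ref{odd} gives $E/D>\varrho(N)p(N)$ for every $\ell\geq2$, again a contradiction.

\subsection{The range $12\leq r\leq30$}
Here we combine the two specializations. Choose a row of Table \ref{tabK} with $r_1\leq r\leq r_2$. In each row $r_1-u_0\geq10$ and $u_0<r_1/2$, and
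\[K\geq\frac{\max(u_0V(r_2),U(r_2))}{G_{r_1}(u_0)}.\]

\begin{lem}\label{termwise} Every even decomposition satisfies
\[m_0(x)m_0(y)\geq\big(\psi(r)-0.0003-K\,G(x,y)\big)\,c(x)c(y).\]
\end{lem}

\begin{proof} If $t(y)\geq10$, then \eqref{split} and Lemma \ref{small} give
\[m_0(y)\geq f(N(y))+\tp(y)-p(N(y))-\eps(y)\geq\big(\psi(t(y))-0.00025\big)\,c(y).\]
Moreover $\psi(t(y))\geq1.002$ in this case. Together with Corollary \ref{low}, this shows that $m_0\geq c$ for both summands of any even decomposition.

Assume $t(x)\leq t(y)$ and put $u=\min(r-t(y),r/2)$. If $u\geq u_0$, then \eqref{gap} gives $KG(x,y)\geq KG_{r_1}(u_0)\geq U(r)$. If $u\leq u_0$, then $t(y)=r-u\geq10$, and concavity gives
\[KG(x,y)\geq KG_{r_1}(u_0)\,u/u_0\geq V(r)\,u.\]
In both cases the claim follows from Lemma \ref{psi}.
\end{proof}

\begin{table}[ht]
\[\begin{array}{ccc|ccc|cc|c}
r_1&r_2&u_0&V(r_2)&U(r_2)&G_{r_1}(u_0)&K&y(r_2)&\mathcal B\\\hline
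12&13&2&0.00572&0.0131&0.0384&0.342&0.0806&0.0310\\
13&15&3&0.00825&0.0251&0.0595&0.422&0.0898&0.0416\\
15&17&4&0.0109&0.0418&0.0850&0.513&0.0973&0.0540\\
17&19&5&0.0136&0.0636&0.1091&0.624&0.1035&0.0691\\
19&22&6&0.0177&0.1061&0.1312&0.810&0.1112&0.0953\\
22&25&7.3&0.0219&0.1607&0.1577&1.02&0.1172&0.126\\
25&27&8&0.0248&0.2041&0.1733&1.18&0.1206&0.149\\
27&29&9&0.0278&0.2534&0.1880&1.35&0.1236&0.175\\
29&30&9.5&0.0293&0.2803&0.1961&1.43&0.1250&0.187
\end{array}\]
\caption{The middle range. The values of $G_{r_1}(u_0)$ are rounded down, all other computed values are rounded up.}\label{tabK}
\end{table}

Put $\omega=w\,c(x)c(y)/p(N)$. We have $\sum\omega>D$ by \eqref{counter}, and $\sum\omega e^G\leq1.001D+1.002Y$ by Proposition \ref{propfour}. By Lemma \ref{small}, $m_0(\beta)\leq(\psi(r)+0.0001)p(N)$. We insert Lemma \ref{termwise} into Proposition \ref{prophaar} and use $G\leq e^G-1$. This yields
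\begin{align*}
(\psi(r)+0.0001)D&\geq(\psi(r)-0.0003+K)\sum\omega-K\sum\omega e^G+\frac{E}{p(N)}-0.1\\
&\geq(\psi(r)-0.0003)D-K(0.001D+1.002Y)+\frac{E}{p(N)}-0.1.
\end{align*}
Thus
\begin{equation}\label{middle}
E/p(N)\leq K(1.002\,Y+0.001\,D)+0.0004\,D+0.1.
\end{equation}
Define the increasing function
\[y(r)=r^{-2}\big(92\,S(28.3/r)+138\,S(84.9/r)\big).\]
For $\ell\geq3$ we have $Y\leq y(r_2)r^2$ and $D\leq3.46\,r^2$. So the right hand side of \eqref{middle} is at most $\mathcal Br^2$, where
\[\mathcal B=K\big(1.002\,y(r_2)+0.0035\big)+0.0021.\]
For $\ell=2$ it is at most $1.2\,\mathcal Br^2$, because $S(2\lambda)\leq0.2\,S(\lambda)$ for $\lambda\geq0.94$. In each row $\mathcal B<\E$. This contradicts Proposition \ref{odd}.

\subsection{The range $r\geq30$}
Here Proposition \ref{propfour} alone suffices. Together with \eqref{counter} it gives
\begin{equation}\label{large}
\Gamma:=\frac{1}{p(N)}\sum_{\rm even}w\,\tp(x)\tp(y)\big(e^{G(x,y)}-1\big)\leq0.001\,D+1.002\,Y.
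\end{equation}
The transformation law of the Eisenstein series $E_2$ shows that
\[S(z)\leq\frac{\pi^2}{8z^2}-\frac1{4z}+10^{-4}\qquad(0<z\leq1.91).\]
The number $Y$ is largest for $\ell=2$, and $1/\lambda\leq(r+0.79)/29.17$. Hence $Y\leq0.16675\,r^2-0.919\,r$. By \eqref{Dbound} and \eqref{large},
\begin{equation}\label{upper}
\Gamma\leq0.1711\,r^2-0.92\,r.
\end{equation}

To bound $\Gamma$ from below, put $\xi(t)=(s-1)(s+0.6)/t$ with $s=\sqrt{t^2+23/24}$. For $t\geq1$ this function is increasing and at most $t-0.2$. For $t\geq15$ it is at most $t-0.3$.

\begin{lem}\label{parabola} Put $\gamma=0.23$ if $30\leq r<40$, and $\gamma=0.25$ if $r\geq40$. Then
\[e^{G_r(u)}-1\geq4\gamma\,\xi(u)\xi(r-u)/r^2\qquad(1\leq u\leq r/2).\]
\end{lem}

\begin{proof} We have $\Phi(30)-\Phi(20)\geq0.261$. So convexity gives, for $u\leq10$,
\begin{equation}\label{chord}
G_r(u)\geq0.0261\,u-0.001281\max(0,u-3.2)^2.
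\end{equation}
For $u\leq14$ the right hand side of the lemma is at most
\[0.92\,(u-0.2)(29.7-u)/900\quad(r<40),\qquad u(40-u)/1600\quad(r\geq40).\]
On $[1,10]$ both of these quadratics lie below \eqref{chord}. On $[10,14]$ they are at most $0.222$ and $0.228$ respectively, while $e^{G_{30}(10)}-1>0.223$ and $e^{G_{40}(10)}-1>0.235$. For $u\geq14$ the right hand side of the lemma is at most $\gamma$, while $e^{G_{30}(14)}-1>0.24$ and $e^{G_{40}(14)}-1>0.26$.
\end{proof}

All terms of $\Gamma$ are nonnegative by \eqref{gap}. We keep those in which $x$ and $y$ are timelike. By \eqref{cs}, \eqref{plow}, \eqref{gap} and Lemma \ref{parabola},
\[w\,\tp(x)\tp(y)\big(e^{G(x,y)}-1\big)\geq\frac{\gamma}{6r^2}\Big(1-\frac1{s(x)}\Big)\Big(1-\frac1{s(y)}\Big)e^{\kappa(s(x)+s(y))}.\]
We apply Lemma \ref{slice} with $h=1$ to the levels with $\nu r>1$. Here $R\geq R_0:=\sqrt{r^2+23/6}$. If the bracket in that lemma is positive at $r$, then it is at least as large at $R$. For the remaining levels its value at $r$ is negative, so we may sum it over all $\ell'$. We have $\sum\nu=(\ell^2-1)/6\ell$ and $\sum\sqrt\nu\leq\pi\ell/8$. With \eqref{pup} and $s=\sqrt{r^2+23/24}$ we obtain
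\[\Gamma\geq\frac{2\gamma}{\sqrt3}\cdot\frac{e^{\kappa(R_0-s)}\sqrt{1-1/r}}{1-0.38/s}\cdot W(\ell)\geq\frac{2\gamma}{\sqrt3}\,e^{3.55/r}\,W(\ell),\]
where
\[W(\ell)=0.8(r-1.2)\Big(r\Big(1-\frac1{\ell^2}\Big)-6\Big(1-\frac1\ell\Big)\Big)-0.605\,\ell\sqrt r.\]
For $2\leq\ell\leq2r/\sqrt3$ and $r\geq30$ we have
\[W(\ell)-W(2)\geq\frac{\ell-2}{\ell}\Big(0.2(r-1.2)(r-10.27)-0.699\,r^{3/2}\Big)\geq-1.3.\]
Since $W(2)=0.6(r-1.2)(r-4)-1.21\sqrt r$, it follows that $W(\ell)\geq0.6(r^2-5.59\,r)$. Therefore
\[\Gamma\geq0.692\,\gamma\,(r^2-2.6\,r).\]
For $30\leq r<40$ this is at least $0.159\,r^2-0.42\,r$. For $r\geq40$ it is at least $0.173\,r^2-0.45\,r$. In both cases it exceeds the bound \eqref{upper}. This completes the proof of Theorem \ref{main}.\qed

\subsection{An example}
The smallest root to which an odd decomposition contributes illustrates how \eqref{haar} works. Take $\beta=(2,10,-1)$, so that $N=20$ and $D=88$. Then $c_\beta(\theta)=627+\cos2\theta$ and $m_0(\beta)=626\frac12$.

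For the summands of even decompositions we have $c_x=c(x)$. So the even terms of \eqref{haar} add up to $88\,c(\beta)$ by \eqref{peterson}. The only odd term comes from $x=y=(1,5,-\frac12)$, and it equals $\frac{19}{2}+\frac{69}{2}=44$. Hence
\[\mult\beta=626\tfrac12-\tfrac{44}{88}=626=p(20)-1,\]
in agreement with the level two formula of \cite{FF}.

\end{document}
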